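# Global well-posedness of the three-dimensional cubic Schrödinger equation with a white noise potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation on the three-dimensional torus, with a renormalized spatial white noise potential, is almost surely globally well-posed. This holds both in the energy space and in the domain of the Anderson Hamiltonian. Uniqueness is unconditional, and the result covers all powers $1<p<37/12$. The main ingredient is a Strichartz estimate that is valid on time intervals polynomially longer than the mean free time of the wave.

## 1. Introduction

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^3$ carry its Haar probability measure. Let $\xi$ be a real white noise, $\mathbb E\,\xi(f)\xi(g)=\beta^2\int fg$, of arbitrary strength $\beta>0$. The Anderson Hamiltonian $H$ is the limit of $-\Delta+\xi_\delta+c_\delta$, where $\xi_\delta$ is a mollification of $\xi$ and $c_\delta\to\infty$ is a renormalization constant [GUZ, La]. We study
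$$i\partial_tu=Hu+\lambda|u|^{p-1}u .\tag{1}$$
For $p=3$ this is the Gross–Pitaevskii equation of a condensate in a disordered medium.

### Previous results

In two dimensions the theory is well developed. Debussche and Weber [DW] solved the cubic equation on the torus, and higher powers and energy solutions are treated in [TV, Za]. The plane is treated in [DLTV, MZ], and the harmonic trap by Mackowiak [Ma].

In three dimensions the best results are the following.

* Gubinelli, Ugurcan and Zachhuber [GUZ] proved *local* well-posedness of the cubic equation on $\mathbb T$ in $\operatorname{Dom}H$.
* De Vecchi, Ji and Zachhuber [DJZ] proved global well-posedness on $\mathbb T$ for the smoother Hartree nonlinearity $(V*|u|^2)u$ with $0\le V\in W^{b,1}$. They need $b>17/20$ in the energy space and $b>0.733$ in $\operatorname{Dom}H$.
* Mouzard and Zachhuber [MZ] constructed energy solutions of (1) on $\mathbb R^3$ by compactness. In this dimension they obtain uniqueness only for Hartree nonlinearities with $b>1/2$.

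To our knowledge, neither uniqueness of energy solutions nor global well-posedness in any space was known for the three-dimensional cubic equation.

### New results

Adding a constant to $H$ only multiplies solutions by a phase. Except in part (d) below, we therefore assume $H\ge1$. Put $\mathcal H^\sigma=\operatorname{Dom}H^{\sigma/2}$. The energy space is $\mathcal H^1=e^WH^1$, where $W$ is a random function recalled in Section 2. An *energy solution* is any $u\in L^\infty_{\rm loc}(\mathcal H^1)$ that satisfies (1) in $\mathcal H^{-1}$.

**Theorem 1.** *Almost surely, the following holds for all $1<p<37/12$ and $\lambda\ge0$.*

*(a) For each $u_0\in\mathcal H^1$ there is exactly one energy solution on $\mathbb R$ with $u(0)=u_0$. It belongs to $C(\mathbb R;\mathcal H^1)$ and to $L^q_{\rm loc}(\mathbb R;L^\infty)$ for all $q<25/12$, and it conserves mass and energy. Uniqueness holds on every time interval, and also for $\lambda<0$.*

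*(b) The map $u_0\mapsto u$ is continuous from $\mathcal H^1$ to $C([-T,T];\mathcal H^1)$ for every $T$. For data in a bounded subset of $\mathcal H^1$,*
$$\|u(t)-\tilde u(t)\|_2\le e^{C(1+|t|)}\|u_0-\tilde u_0\|_2 .$$

*(c) If $u_0\in\operatorname{Dom}H$, then $u\in C(\mathbb R;\operatorname{Dom}H)\cap C^1(\mathbb R;L^2)$ and $\|Hu(t)\|_2\le Ce^{C|t|}$.*

*In addition, the solution is the limit of the regularized ones:*

*(d) Let $u_0=e^Wv_0$ with $v_0\in H^1$. Let $u_\delta$ be random global $H^1$ solutions of the equation with potential $\xi_\delta+c_\delta$ and data $e^{W_\delta}v_0$, whose mass and energy never exceed their initial values. Then $e^{-W_\delta}u_\delta\to e^{-W}u$ in $C([-T,T];H^1)$ in probability.*

The proof rests on a linear estimate. For dyadic $N\ge1$ let $\Pi_N=\mathbf 1_{[N^2,4N^2)}(H)$.

**Theorem 2.** *Almost surely, for every $\varepsilon>0$ there is $C$ such that for all $N$ and $f$,*
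$$\|e^{-itH}\Pi_Nf\|_{L^2([0,N^{-23/24}];L^\infty)}\le CN^{1/2+\varepsilon}\|f\|_2 .\tag{2}$$
*Consequently, for $2\le q\le\infty$ and $\sigma>\frac32-\frac{25}{24q}$,*
$$\|e^{-itH}f\|_{L^q([0,1];L^\infty)}\lesssim\|f\|_{\mathcal H^\sigma}.\tag{3}$$

In particular, a normalized eigenfunction with eigenvalue $E$ is bounded by $CE^{47/96+\varepsilon}$. This is a power saving over the exponent $1/2$ of the local Weyl law.

### The method

Estimate (2) is the Euclidean bound, and what matters is the length of the time interval. The pathwise method of [DJZ] treats a conjugate of $H$ as a perturbation of $-\Delta$ of order $3/2+$. At frequency $N$ this is perturbative up to time $N^{-3/2-}$.

Even the semiclassical time $N^{-1}$, used by Burq, Gérard and Tzvetkov [BGT] on smooth manifolds, gives (3) with $q=2$ only for $\sigma>1$. Heuristically, $N^{-1}$ is also the mean free time, after which the wave has been scattered and no longer resembles a free wave. We go beyond this time and reach $\sigma>47/48$, which is below the energy level.

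Section 3 studies the resolvent $G$ of a Gaussian matrix model. We split $G$ into a combination of three Ornstein–Uhlenbeck averages and a remainder. Each average is close to a *damped* resolvent, and so only sees times up to $N^{-1}$. The remainder has no Wiener chaos of order below three, so its third Gaussian derivative controls it. The third derivatives at different energies are almost orthogonal, and this gives the gain. Section 4 reduces $H$ to the matrix model, and Sections 5 and 6 prove the theorems.

Two ideas come from the work of Black, Drogin and Hernández on the lattice Anderson model [BDH1, BDH2]. They use the noncommutative Khintchine inequality up to the mean free time, and concentration together with a self-consistent equation beyond it. The time slicing in Section 6 follows [BGT, KT].

We have not optimized the exponents. We do not treat $37/12\le p\le5$, nor $\mathbb R^3$ with or without a trap.

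## 2. Preliminaries

### 2.1 The operator

We use the following known description of $H$ [GUZ, MvZ, MO, DJZ]. Write $C^{\alpha-}=\bigcap_{\varepsilon>0}C^{\alpha-\varepsilon}$ for Hölder–Besov spaces. Let $X=-(1-\Delta)^{-1}\xi\in C^{1/2-}$, with Wick square $:\!|\nabla X|^2\!:\ \in C^{-1-}$.

*Almost surely there are real $Y\in C^{1-}$ and $Z\in C^{-1/2-}$, with $\Delta Y+:\!|\nabla X|^2\!:\ \in C^{-1/2-}$, for which the following holds. With $W=X+Y$ and $a=e^{2W}$, $H$ is the operator of the closed form*
$$\langle He^Wv,e^Ww\rangle=\int a\nabla v\cdot\nabla\bar w+\langle Z,v\bar w\rangle,\qquad v,w\in H^1.\tag{4}$$
*The mollified operators have the same representation, and $(W_\delta,Z_\delta)\to(W,Z)$ in probability in $C^{1/2-}\times C^{-1/2-}$.*

In the notation of [DJZ, §2.1], our $Z$ is $e^{2W}(1-\Delta)Z$ up to sign. This product depends continuously on their enhanced noise, which contains $\nabla Z\odot\nabla W$, by paralinearization and the commutator lemma of [GIP]. Shifting $H$ by a constant changes only $Z$.

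By duality and interpolation,
$$|\langle Z,v\bar w\rangle|\lesssim\|v\bar w\|_1^{1/3}\|v\bar w\|_{W^{1,1}}^{2/3}.\tag{5}$$
Hence $\|u\|_{\mathcal H^1}\asymp\|e^{-W}u\|_{H^1}$. The space $\mathcal H^1$ embeds in $L^6$, and compactly in $L^\nu$ for $\nu<6$. By interpolation, $\mathcal H^\sigma=e^WH^\sigma=H^\sigma$ for $0\le\sigma<1/2$.

### 2.2 Notation

Unmarked norms are $L^2$ norms or $L^2$ operator norms. Until Section 6, $N$ is large and dyadic, and
$$K=N\log N,\quad L=N^{1/24},\quad\eta=N/L,\quad\Lambda=N^{5/4},\quad I=[N^2/2,5N^2].$$

Fix a smooth radial function $0\le s\le1$ with $s(k)=1$ for $|k|\le\frac12$ and $s(k)=0$ for $|k|\ge1$. With $D=-i\nabla$, put $S_M=s(D/M)$ and $T_M=S_{2M}-S_M$. For $b\in C^\alpha$, $0<\alpha<1$, the commutators $[S_M,b]$, $[T_M,b]$ and $M^{-1}[T_M\nabla,b]$ are $O(M^{-\alpha})$ on every $L^\nu$.

For a random $A\ge0$ and a deterministic $B$, we write $A\prec B$ if
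$$\|A\|_{L^m(\mathbb P)}\le C_{m,\varepsilon}N^\varepsilon B\quad\text{for all }m<\infty,\ \varepsilon>0,$$
uniformly in any parameters. This relation is stable under products, conditional expectations and integration in parameters. Whenever we take a supremum over energies, positions or times, the quantity is Lipschitz in them with constant $\prec N^C$. A net of polynomial size then shows that the supremum obeys the same bound.

In pathwise arguments, constants may depend on the realization of the noise. We write $A\lessapprox B$ if $A\le C_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$. By Borel–Cantelli, $A\prec B$ implies $A\lessapprox B$ almost surely.

### 2.3 Standard tools

Write $\xi=\beta\sum_jg_j\varphi_j$, where $(\varphi_j)$ is the real orthonormal trigonometric basis and the $g_j$ are independent standard Gaussians.

* **(T1)** (Noncommutative Khintchine inequality, e.g. [Tr].) For deterministic matrices of size at most $N^C$,
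$$\Big\|\sum g_jA_j\Big\|\prec\Big\|\sum A_jA_j^*\Big\|^{1/2}+\Big\|\sum A_j^*A_j\Big\|^{1/2}.$$
* **(T2)** (Gaussian Poincaré inequality [Pi].) If $\Phi$ is a smooth Hilbert-valued function of finitely many $g_j$, with bounded derivatives, then $\|\Phi-\mathbb E\Phi\|_{L^m(\mathbb P)}\le C_m\|\mathcal D\Phi\|_{L^m(\mathbb P)}$. Here $\mathcal D\Phi=(\partial_{g_j}\Phi)_j$ carries the $\ell^2$ norm.
* **(T3)** (Sogge [So].) $\|\mathbf 1_{[j,j+1)}(|D|)\|_{2\to4}\lesssim(1+j)^{1/4}$.
* **(T4)** (Landau's lattice point bound.) $\#\{k\in\mathbb Z^3:|k|\le\rho\}=\frac{4\pi}3\rho^3+O(\rho^{3/2})$ for $\rho\ge1$.
* **(T5)** For $|t|\le1/K$, the kernel of $e^{it\Delta}S_{2K}$ is $O(\min(K^3,|t|^{-3/2}))$. This follows from the Euclidean bound by Poisson summation; compare [BGT].

### 2.4 Elliptic estimates

Let $W_\Lambda=S_\Lambda W$, and define $X_\Lambda,Y_\Lambda$ in the same way. Put $a_\Lambda=e^{2W_\Lambda}$ and
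$$H_\Lambda=-\Delta+V,\qquad V=\Delta W_\Lambda+|\nabla W_\Lambda|^2 .$$
Then $H_\Lambda\ge0$ has the representation (4), with $(W_\Lambda,0)$ in place of $(W,Z)$. Let $\mathcal E$ and $\mathcal E_\Lambda$ be the spectral subspaces of $H$ and $H_\Lambda$ for $[0,10N^2]$. Both are finite-dimensional.

**Lemma 3.** *Eigenfunctions of $H$ are bounded. For $u\in\mathcal E$ and $v=e^{-W}u$,*
$$\|v\|_{H^1}\lesssim N\|u\|,\qquad\|\nabla(1-S_{\Lambda/8})v\|\lessapprox N\Lambda^{-1/2}\|u\|,\tag{6}$$
$$\|u\|_\infty\le\|S_Ku\|_\infty+\frac C{\log N}\big(\|u\|_\infty+N^{-2}\|Hu\|_\infty\big),\tag{7}$$
$$\|u\|_\infty\lessapprox N^{3/2}\|u\|.\tag{8}$$
*The bounds (6) also hold for $u\in\mathcal E_\Lambda$ and $v=e^{-W_\Lambda}u$.*

*Proof.* The first bound follows from (4) and (5). Also by (4), $-\operatorname{div}(a\nabla v)=g$, where $g=e^WHu-Zv$. Hence
$$T_M\Delta v=-a^{-1}T_Mg+[T_M\operatorname{div},a^{-1}](a\nabla v).$$
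Multiplication by $Z$ maps $W^{1,\nu}$ to $B^{-1/2-\varepsilon}_{\nu,\infty}$. So for $2\le\nu\le\infty$,
$$M^2\|T_Mv\|_\nu\lesssim\|T_M(e^WHu)\|_\nu+M^{1/2+\varepsilon}\|v\|_{W^{1,\nu}}.\tag{9}$$
For an eigenfunction with $v\in W^{1,\nu}$, this gives $\nabla v\in B^{1/2-\varepsilon}_{\nu,\infty}$. Starting from $\nu=2$, finitely many Sobolev embeddings give $v\in W^{1,\infty}$.

Let $\tau_M$ be the norm of $T_Me^{-W}:\mathcal E\to L^2$. Write $e^WHu=a\,e^{-W}Hu$, note that $Hu\in\mathcal E$, and commute $T_M$ with $a$. Then (9) gives
$$M^2\tau_M\lesssim N^2\tau_M+N^2M^{-1/2+\varepsilon}+NM^{1/2+\varepsilon}.$$
For $M\ge\Lambda/8$ the first term is absorbed, so $\tau_M\lesssim NM^{-3/2+\varepsilon}$. Summing over $M$ proves (6). The same argument applies to $H_\Lambda$, uniformly in $\Lambda$.

Next, sum (9) with $\nu=\infty$ over dyadic $M\ge N$, and use Bernstein's inequality for $S_Nv$. After absorbing the last term we get
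$$\|\nabla v\|_\infty\lesssim N\|u\|_\infty+N^{-1}\|Hu\|_\infty .$$
Since $(1-S_K)u=e^W(1-S_K)v-[S_K,e^W]v$, this proves (7). Finally, (7) shows that the norm $B$ of the inclusion $\mathcal E\subset L^\infty$ satisfies $B\le CK^{3/2}+CB/\log N$. This proves (8). ∎

## 3. The matrix model

Let $P=\mathbf 1_{|D|\le K}$. On $\operatorname{Ran}P$ define
$$H_P(\xi)=P(-\Delta+\xi)P,\qquad\Omega=\Omega_E=|-\Delta-E|+N\quad(E\in I).$$
We abbreviate $H_P=H_P(\xi)$. Inverses and powers are taken on $\operatorname{Ran}P$ and extended by zero.

The symbol of $\Omega$ is $\gtrsim N\langle|k|-\sqrt E\rangle$. Splitting into unit shells, and using (T3) and Cauchy–Schwarz, we get
$$\|\Omega^{-1/2}\|\le N^{-1/2},\qquad\|\Omega^{-1/2}\|_{2\to4}\prec N^{-1/4},\qquad\|\Omega^{-1/2}\|_{2\to\infty}^2=\operatorname{tr}\Omega^{-1}\prec N.\tag{10}$$

Let $\mu:I\to\mathbb R$ be deterministic, with $|\mu(E)-E|\lesssim K$ and $|\mu'|\lesssim1$. Put
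$$G=G_E=(H_P-\mu(E)-i\eta)^{-1}.$$
Since $H_P$ is real, $G(x,y)=G(y,x)$. Also $\operatorname{Im}G=\eta GG^*=\eta G^*G$. This section proves the following estimate.

**Proposition 4.** *There is a random $\kappa\prec1$ such that for all $F\in L^2([0,1/\eta];L^1)$, with $F_E=\int e^{itE}F(t)\,dt$,*
$$\int_I\big\langle(\Omega_E^{-1}+\operatorname{Im}G_E)F_E,F_E\big\rangle\,dE\le\kappa N\|F\|_{L^2L^1}^2 .$$

### 3.1 A priori bounds

**Lemma 5.** *Let $\zeta=\xi$ or $\zeta=S_\Lambda\xi$. Let $A,B$ be deterministic operators on the frequencies $|k|\le N^2$, extended by zero. Then*
$$\|A\zeta B\|\prec\|A\|\,\|B\|_{2\to\infty}+\|A^*\|_{2\to\infty}\|B\|.$$

*Proof.* Let $(e_i)$ be an orthonormal basis. By Parseval's identity, for any $h$,
$$\sum_j\|B^*(\varphi_jh)\|^2=\int|h|^2\sum_i|Be_i|^2\le\|h\|^2\|B\|_{2\to\infty}^2 .\tag{11}$$
Taking $h=A^*f$ bounds the first variance in (T1). The second is symmetric. The cutoff $S_\Lambda$ only decreases both. ∎

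**Lemma 6.** *Let $z=z(E)$ be deterministic with $|z-E|\prec N$. There is a random $\kappa\prec1$ such that for all $E\in I$, $|r|\le1$ and $\psi\in\operatorname{Ran}P$,*
$$\|\Omega^{1/2}\psi\|\le\kappa\big(\|\Omega^{-1/2}(H_P(r\xi)-z)\psi\|+N^{1/2}\|\psi\|\big).\tag{12}$$
*If $\operatorname{Im}z\ne0$, then*
$$\|\Omega^{1/2}(H_P(r\xi)-z)^{-1}\Omega^{1/2}\|\prec N/|\operatorname{Im}z|.\tag{13}$$

*Proof.* Fix $\varepsilon>0$ and put $\Omega'=\Omega+N^{1+\varepsilon}$. By Lemma 5 and (10), $\|\Omega'^{-1/2}\xi\Omega'^{-1/2}\|\prec N^{-\varepsilon/2}$. So this norm is at most $1/2$ for all $E$, outside an event of probability $O(N^{-m})$ for every $m$. Comparing symbols gives
$$\|\Omega'^{1/2}\psi\|\le\|\Omega'^{-1/2}(-\Delta-z)\psi\|+3N^{(1+\varepsilon)/2}\|\psi\|.$$
Insert $-\Delta=H_P(r\xi)-rP\xi P$ and absorb the noise term. This gives (12) with $\kappa\le6N^{\varepsilon/2}$. On the exceptional event, (12) holds trivially with $\kappa=N$. Hence the best constant is $\prec1$.

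Now let $\psi=(H_P(r\xi)-z)^{-1}\Omega^{1/2}f$ with $\|f\|=1$, and put $A=\|\Omega^{1/2}\psi\|$. Taking imaginary parts gives $|\operatorname{Im}z|\,\|\psi\|^2\le A$. Thus (12) gives $A\le\kappa\big(1+(NA/|\operatorname{Im}z|)^{1/2}\big)$, which implies (13). ∎

In particular, by (10) and (13),
$$\|\Omega^{1/2}G\Omega^{1/2}\|\prec L,\quad|G(x,x)|\prec NL,\quad\|G\delta_x\|\prec L,\quad\|G\delta_x\|_4\prec N^{1/4}L.\tag{14}$$

### 3.2 Averaged resolvents are damped

Let $\xi'$ be an independent copy of $\xi$. For $|r|<1$ let
$$O_r\Phi(\xi)=\mathbb E'\,\Phi\big(r\xi+\sqrt{1-r^2}\,\xi'\big)$$
be the Ornstein–Uhlenbeck average. It is a contraction on every $L^m(\mathbb P)$, and $O_0=\mathbb E$. Averaging removes the factor $L$ from the first bound in (14).

**Lemma 7.** *For $r\in\{0,\pm\frac12\}$ we have $\|\Omega^{1/2}(O_rG)\Omega^{1/2}\|\prec1$. Moreover,*
$$\|G\delta_x\|_3\prec N^{1/6}L^{1/2}.\tag{15}$$

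*Proof.* Put $z=\mu(E)+i\eta$, $d(x)=\beta^2G(x,x)$ and $\Sigma=\mathbb E\,d(x)$. By stationarity $\Sigma$ does not depend on $x$. Also $\operatorname{Im}\Sigma\ge0$ and $|\Sigma|\prec NL$.

Since $\partial_{g_j}G=-\beta G\varphi_jG$, we have $|\mathcal Dd(x)|=\beta^3\|G\delta_x\|_4^2$. By (T2) and (14),
$$\|d-\Sigma\|_\infty\prec N^{1/2}L^2.\tag{16}$$

The operator $\sum_j\varphi_jG\varphi_j$ is multiplication by $G(x,x)$. Apply $O_r$ to the identity $(H_P-z)G=P$ and integrate by parts in $\xi'$. This gives
$$(H_P(r\xi)-z)O_rG-(1-r^2)O_r(PdG)=P.$$
Setting $\widetilde G_r=(H_P(r\xi)-z-(1-r^2)\Sigma)^{-1}$, we obtain
$$O_rG=\widetilde G_r+(1-r^2)\widetilde G_r\,O_r\big((d-\Sigma)G\big).\tag{17}$$

We claim that
$$\operatorname{Im}\Sigma\gtrsim N,\qquad|\Sigma|\prec N.\tag{18}$$
Write $z+\Sigma=E_*+i\gamma$. Then $E_*\asymp N^2$ and $\eta\le\gamma\le N^{3/2}$. Since $\eta\gg N^{1/2}$, (T4) shows that the number of $|k|\le K$ with $||k|^2-E_*|\le2^j\gamma$ is $\lesssim K2^j\gamma$ for all $j\ge0$. It also shows that this number is $\gtrsim N\gamma$ for $j=0$. Hence
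$$N\lesssim\operatorname{Im}\operatorname{tr}\widetilde G_0=\sum_{|k|\le K}\frac\gamma{(|k|^2-E_*)^2+\gamma^2}\lesssim K,$$
and $\|\widetilde G_0\delta_x\|^2\lesssim K/\gamma\prec L$. Evaluating the kernel of (17) at $(x,x)$ with $r=0$, and using (14) and (16), we get
$$|\Sigma-\beta^2\operatorname{tr}\widetilde G_0|\prec L^{1/2}\cdot N^{1/2}L^2\cdot L=N^{31/48}.$$
Thus $\operatorname{Im}\Sigma\gtrsim N$. The same counting gives $|\operatorname{tr}\widetilde G_0|\lesssim K\log N$, and (18) follows.

By (18) and (13), $\|\Omega^{1/2}\widetilde G_r\Omega^{1/2}\|\prec1$. Then (17), (16), (14) and (10) give
$$\|\Omega^{1/2}(O_rG)\Omega^{1/2}\|\prec1+N^{-1}\cdot N^{1/2}L^2\cdot L\prec1 .$$

Finally, (16) and (18) give $\|G\delta_x\|^2=\eta^{-1}\operatorname{Im}G(x,x)\prec L$. By (12), $\|\Omega^{1/2}G\delta_x\|\prec(NL)^{1/2}$, so $\|G\delta_x\|_4\prec N^{1/4}L^{1/2}$. Interpolation between $L^2$ and $L^4$ gives (15). ∎

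### 3.3 Different energies decorrelate

For $E,E'\in I$ let $\Gamma$ be the integral operator with kernel $\Gamma(x,y)=G_E(x,y)\overline{G_{E'}(x,y)}$. Let $\Gamma^{(4)}(x,y)$ be the kernel of its fourth power, and put $\theta=|E-E'|/N$.

**Lemma 8.** $\ |\Gamma^{(4)}(x,y)|\prec N^{2/3}L^6(1+\theta)^{-1}$.

*Proof.* We first show that for a multiplication operator $h$,
$$\|\Omega_E^{-1/2}h\,\Omega_{E'}^{-1/2}\|_{HS}\prec\|Q^{1/2}h\|,\qquad Q=(1+|D|+\theta)^{-1}.\tag{19}$$
The square of the left side is $\sum_n|\hat h(n)|^2A(n)$, where
$$A(n)\lesssim N^{-2}\int_{|k|,|k+n|\le2K}\frac{dk}{\langle|k|-\sqrt{E'}\rangle\,\langle|k+n|-\sqrt E\rangle}.$$
We replaced the lattice sum by an integral, which is allowed because both brackets change by bounded factors under unit shifts. For the same reason, $n=0$ may be replaced by a unit vector.

In the coordinates $\rho=|k|$, $\rho'=|k+n|$ we have $dk=2\pi\rho\rho'|n|^{-1}d\rho\,d\rho'$ and $|\rho'-\rho|\le|n|$. Integrating first with $\tau=\rho'-\rho$ fixed gives
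$$A(n)\prec\frac1{|n|}\int_{|\tau|\le|n|}\frac{d\tau}{\langle\tau-(\sqrt E-\sqrt{E'})\rangle}\prec\frac1{|n|+\theta}.$$
This proves (19).

Next, $\iint f(x)\Gamma(x,y)h(y)\,dx\,dy=\operatorname{tr}(fG_EhG_{E'}^*)$. The modulus of this trace is at most
$$\|\Omega_{E'}^{-1/2}f\Omega_E^{-1/2}\|_{HS}\,\|\Omega_E^{1/2}G_E\Omega_E^{1/2}\|\,\|\Omega_E^{-1/2}h\Omega_{E'}^{-1/2}\|_{HS}\,\|\Omega_{E'}^{1/2}G_{E'}^*\Omega_{E'}^{1/2}\|.$$
By (14) and (19), $\Gamma=Q^{1/2}\Gamma_0Q^{1/2}$ with $\|\Gamma_0\|\prec L^2$.

Since $L^{3/2}\subset H^{-1/2}$, (15) gives
$$\|Q^{1/2}\Gamma(x,\cdot)\|\lesssim\|G_E\delta_x\|_3\|G_{E'}\delta_x\|_3\prec N^{1/3}L,$$
and the same holds for $\Gamma(\cdot,y)$. The lemma follows from
$$|\Gamma^{(4)}(x,y)|\le\|Q^{1/2}\Gamma(x,\cdot)\|\,\|\Gamma_0Q\Gamma_0\|\,\|Q^{1/2}\Gamma(\cdot,y)\|.\qquad∎$$

### 3.4 Proof of Proposition 4

*Step 1: the free term.* Let $\rho(x)=(\sin(x/2)/(x/2))^2$. Its Fourier transform is bounded and supported in $[-1,1]$. As Fourier multipliers,
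$$\Omega_E^{-1}\lesssim\log N\sum_\gamma\gamma^{-1}\rho\big((E+\Delta)/\gamma\big)S_{2K},$$
where $\gamma$ runs over the $O(\log N)$ values $2^jK\le4K^2$ with $j\ge0$.

Each term on the right is nonnegative, so we may extend its $E$-integral to $\mathbb R$. The result is a quadratic form in $F$ given by convolution in time with $\hat\rho(\gamma t)e^{it\Delta}S_{2K}$. This vanishes for $|t|>1/K$. By (T5), its kernel has $L^1_tL^\infty_x$ norm $O(K)$. Young's inequality gives
$$\int_I\langle\Omega_E^{-1}F_E,F_E\rangle\,dE\lesssim N(\log N)^3\|F\|_{L^2L^1}^2.\tag{20}$$

*Step 2: the splitting.* Define
$$\mathcal R=1-3O_{1/2}+3O_0-O_{-1/2}.$$
Then $G=3O_{1/2}G-3O_0G+O_{-1/2}G+\mathcal RG$. By Lemma 7 and (20), the three averages contribute $\prec N\|F\|^2_{L^2L^1}$ to $\int_I\langle G_EF_E,F_E\rangle\,dE$, uniformly in $F$.

*Step 3: the remainder.* Put
$$\Phi=\Phi(t,x,y)=\int_Ie^{itE}G_E(x,y)\,dE.$$
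We have $\mathcal D^jO_r=r^jO_r\mathcal D^j$, and
$$1-3(\tfrac12)^j+3\cdot\mathbf 1_{j=0}-(-\tfrac12)^j=0\qquad(j=0,1,2).$$
So $\mathbb E\,\mathcal D^j\mathcal R\Phi=0$ for $j=0,1,2$. Three applications of (T2) give
$$\|\mathcal R\Phi\|_{L^m(\mathbb P)}\lesssim_m\|\mathcal D^3\Phi\|_{L^m(\mathbb P)}.$$

Identify $\mathcal D^3\Phi$ with a function in $L^2(\mathbb T\times\mathbb T\times\mathbb T)$. Up to a constant, it is the symmetrization of
$$(x_1,x_2,x_3)\mapsto\int_Ie^{itE}G_E(x,x_1)G_E(x_1,x_2)G_E(x_2,x_3)G_E(x_3,y)\,dE.$$
Expanding the square and using Lemma 8,
$$|\mathcal D^3\Phi|^2\lesssim\iint_{I\times I}|\Gamma^{(4)}(x,y)|\,dE\,dE'\prec N^{3}\cdot N^{2/3}L^6.$$
Hence $\sup_{|t|\le1,x,y}|\mathcal R\Phi|\prec N^{11/6}L^3$. Finally,
$$\Big|\int_I\langle(\mathcal RG_E)F_E,F_E\rangle\,dE\Big|\le\sup|\mathcal R\Phi|\,\|F\|_{L^1L^1}^2\le\eta^{-1}\sup|\mathcal R\Phi|\,\|F\|_{L^2L^1}^2,$$
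and $\eta^{-1}N^{11/6}L^3=N^{5/6}L^4=N$. Taking imaginary parts and adding (20) completes the proof. ∎

## 4. Reduction to the matrix model

From now on we take $\mu(E)=E+b(E)-c$, where
$$b(E)=\beta^2\sum_{|l|>K}\frac{s(l/\Lambda)^2}{|l|^2-E},\qquad c=\mathbb E|\nabla X_\Lambda|^2=\beta^2\sum_l\frac{s(l/\Lambda)^2|l|^2}{(1+|l|^2)^2}.$$
The terms of $c$ with $|l|\le K$ sum to $O(K)$. For $|l|>K$, the summands of $b$ and $c$ differ by $O(N^2|l|^{-4})$. Thus $|\mu(E)-E|\lesssim K$. Also $|\mu'|\lesssim1$, so Section 3 applies.

Define the linear map
$$J=P\,\mathbf 1_{[0,10N^2]}(H_\Lambda)\,e^{W_\Lambda-W}.$$
It sends approximate eigenfunctions of $H$ to approximate eigenfunctions of $H_P$.

**Proposition 9.** *Almost surely, for all large $N$, all $E\in I$ and all $u\in\mathcal E$ with $\|(H-E)u\|\le\eta\|u\|$,*
$$\|(P-J)u\|\lessapprox N^{-5/8}\|u\|,\tag{21}$$
$$\|\Omega_E^{-1/2}(H_P-\mu(E))Ju\|\lessapprox\eta N^{-1/2}\|u\|.\tag{22}$$

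*Proof.* Normalize $\|u\|=1$ and put $v=e^{-W}u$. Decompose $e^{W_\Lambda}v=U+U^\perp$ with $U\in\mathcal E_\Lambda$ and $U^\perp\perp\mathcal E_\Lambda$. Then $Ju=PU$.

*Step 1: from $H$ to $H_\Lambda$.* For $w\in H^1$, (4) gives
$$\begin{aligned}\langle(H_\Lambda-E)e^{W_\Lambda}v,e^{W_\Lambda}w\rangle={}&\langle(H-E)u,e^Ww\rangle-\langle Z,v\bar w\rangle\\&-\int(a-a_\Lambda)(\nabla v\cdot\nabla\bar w-Ev\bar w).\end{aligned}\tag{23}$$
Put $[w]=\|w\|+N^{-1}\|\nabla w\|$. By (5) and (6), the first two terms on the right are $\lesssim(\eta+N^{2/3})[w]$. Since $\|W-W_\Lambda\|_\infty\lessapprox\Lambda^{-1/2}$, the third is $\lessapprox N^2\Lambda^{-1/2}[w]$.

First take $e^{W_\Lambda}w=U^\perp$, and put $A=\|H_\Lambda^{1/2}U^\perp\|$. The left side of (23) is at least $A^2/2$, and $[w]\lesssim A/N$. Hence $\|U^\perp\|\le A/N\lessapprox\Lambda^{-1/2}$. It follows that $\|u-U\|\lessapprox\Lambda^{-1/2}$, which proves (21).

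Next take $e^{W_\Lambda}w\in\mathcal E_\Lambda$ of norm one. In this case the third term in (23) is smaller. Write
$$a-a_\Lambda=2a_\Lambda(W-W_\Lambda)+O_{L^\infty}(\Lambda^{-1+\varepsilon}).$$
Let $S=S_{\Lambda/8}$. By (6) and the commutator bound, each $h\in\{a_\Lambda\nabla v,\ Na_\Lambda v,\ \nabla w,\ Nw\}$ satisfies
$$\|h\|\lesssim N,\qquad\|(1-S)h\|\lessapprox N\Lambda^{-1/2}.$$
For two such functions, $\int(W-W_\Lambda)\,Sh\cdot\overline{Sh'}=0$ by Fourier support. So the third term is $\lessapprox N^2/\Lambda=N^{3/4}$. We conclude that
$$f:=(-\Delta+V-E)U\quad\text{satisfies}\quad\|f\|\lesssim\eta.\tag{24}$$

*Step 2: the potential.* Put $\zeta=S_\Lambda\xi$ and $V'=V-\zeta$. We have $\Delta X=X+\xi$, $\|\nabla X_\Lambda\|_\infty\lessapprox\Lambda^{1/2}$ and $\|\nabla Y_\Lambda\|_\infty\lessapprox1$. Together with the equation for $Y$ in Section 2.1, this gives
$$V'=c+\Theta+O_{L^\infty}(\Lambda^{1/2+\varepsilon}),\qquad\Theta=\ :\!|\nabla X_\Lambda|^2\!:-\,S_\Lambda\!:\!|\nabla X|^2\!:.$$

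Only the frequencies $|n|\le2K$ of $\Theta$ enter $P\Theta P$. In the corresponding coefficients $\hat\Theta(n)$, all pairs of modes of $X$ cancel unless both have size $\gtrsim\Lambda$. Thus
$$\mathbb E|\hat\Theta(n)|^2\lesssim\sum_{|l|\gtrsim\Lambda}|l|^{-4}\lesssim\Lambda^{-1}.$$
These coefficients are orthogonal by stationarity, and they lie in the second chaos. By hypercontractivity, this part of $\Theta$ has supremum norm $\prec K^{3/2}\Lambda^{-1/2}\prec N^{7/8}$. Altogether,
$$P\zeta P=P\xi P,\quad\|\zeta\|_\infty\lessapprox N^{15/8},\quad\|V'\|_\infty\lessapprox N^{5/4},\quad\|P(V'-c)P\|\lessapprox N^{7/8}.\tag{25}$$

*Step 3: random operators involving high frequencies.* Let $R=(1-P)(-\Delta-E)^{-1}$. Then $\|R\|\lesssim N^{-2}$ and $\|R\|_{2\to\infty}\lesssim N^{-1/2}$. Next to $\zeta P$ or $P\zeta$ we may restrict $R$ to the frequencies $|l|\le2\Lambda$, so Lemma 5 gives
$$\|R\zeta P\|=\|P\zeta R\|\prec N^{-1/2}.\tag{26}$$

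Let $\Xi=P\zeta R\zeta P$. Its mean is the Fourier multiplier with symbol
$$\beta^2\sum_{|l|>K}\frac{s((l-k)/\Lambda)^2}{|l|^2-E}=b(E)+O(K^2/\Lambda),\qquad|k|\le K.\tag{27}$$
Here the first-order Taylor term in $k$ cancels under $l\mapsto-l$. We claim that the fluctuation satisfies
$$\|\Omega^{-1/2}(\Xi-\mathbb E\Xi)\Omega^{-1/2}\|\prec N^{-1/2}.\tag{28}$$

Let $\zeta'$ be an independent copy of $\zeta$. Then $\zeta_\pm=(\zeta\pm\zeta')/\sqrt2$ are again independent copies, and
$$\zeta R\zeta-\zeta'R\zeta'=\zeta_+R\zeta_-+\zeta_-R\zeta_+.$$
By Jensen's inequality it suffices to bound $A\zeta_-\Omega^{-1/2}$, where $A=\Omega^{-1/2}\zeta_+R$.

Lemma 5 and (10) give $\|A\|\prec N^{-1}$. By (11), the Gaussian vector $A\delta_x$ satisfies
$$\mathbb E\|A\delta_x\|^2\lesssim\|\Omega^{-1/2}\|_{2\to\infty}^2\|R\delta_x\|^2\prec1 .$$
Hence $\|A^*\|_{2\to\infty}=\sup_x\|A\delta_x\|\prec1$. Applying Lemma 5 conditionally on $\zeta_+$ gives
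$$\|A\zeta_-\Omega^{-1/2}\|\prec N^{-1}N^{1/2}+N^{-1/2},$$
which proves (28).

*Step 4: from $H_\Lambda$ to $H_P$.* Write $U=U_0+U_1$ with $U_0=PU=Ju$. Applying $R$ to (24) gives
$$U_1=-R\zeta U_0+Rg,\qquad g=f-V'U-\zeta U_1 .$$
By (25) and (26),
$$\|U_1\|\lessapprox N^{-1/2}+N^{-2}\big(N^{5/4}+N^{15/8}\|U_1\|\big).$$
Thus $\|U_1\|\lessapprox N^{-1/2}$ and $\|g\|\lessapprox N^{11/8}$.

Applying $P$ to (24) and substituting for $U_1$ gives
$$\begin{aligned}(H_P-\mu(E))U_0={}&(\Xi-\mathbb E\Xi)U_0+Pf\\&+(\mathbb E\Xi-b(E))U_0-P(V'-c)U_0-PV'U_1-P\zeta Rg.\end{aligned}$$
By (25)–(27), the four terms on the second line are $\lessapprox N^{7/8}\le\eta$ in $L^2$. With (24) and (28), this yields
$$\|\Omega^{-1/2}(H_P-\mu(E))U_0\|\lessapprox\eta N^{-1/2}+N^{-1/2}\|\Omega^{1/2}U_0\|.\tag{29}$$
Insert (29) into (12) and absorb the last term. We get $\|\Omega^{1/2}U_0\|\lessapprox N^{1/2}$. Now (29) gives (22). ∎

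## 5. Proof of Theorem 2

Let $f\in\operatorname{Ran}\Pi_N$ with $\|f\|=1$, and put $u(t)=e^{-itH}f$. Space-time norms are taken over $[0,1/\eta]$. Let $C_N$ be the supremum of $\|u\|_{L^2L^\infty}$ over such $f$. It is finite by Lemma 3, so we may assume that $N$ is large. By (7) and $S_K=S_KP$,
$$C_N\le C\sup_f\|Pu\|_{L^2L^\infty}+CC_N/\log N .$$
It therefore suffices to show that $\|Pu\|_{L^2L^\infty}\lessapprox N^{1/2}$.

Take a smooth $\chi\ge0$ supported in $[-1,1]$ with $\int\chi=1$. Let $\phi(t)=\int\chi(\tau)e^{-it\tau}d\tau$, so that $|\phi|\ge1/2$ on $[0,1]$. Put $u_E=\eta^{-1}\chi((E-H)/\eta)f$. Then
$$\phi(\eta t)u(t)=\int_Ie^{-itE}u_E\,dE,\qquad\int_I\|u_E\|^2dE\lesssim\eta^{-1},$$
and each $u_E$ satisfies the hypotheses of Proposition 9.

By Bernstein's inequality, Plancherel's theorem in $t$, and (21),
$$\|(P-J)u\|_{L^2L^\infty}\lessapprox N^{3/2}N^{-5/8}\eta^{-1/2}\le N^{1/2}.$$

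We estimate $Ju$ by duality. For $F\in L^2([0,1/\eta];L^1)$,
$$\int\langle\phi(\eta t)Ju(t),F(t)\rangle\,dt=\int_I\big\langle(H_P-\mu(E)-i\eta)Ju_E,\ G_E^*F_E\big\rangle\,dE.$$
Use (22) for the first factor, and (12) with $z=\mu(E)-i\eta$ for the second. The integrand is then
$$\begin{aligned}&\lessapprox\eta N^{-1/2}\|u_E\|\big(\|\Omega_E^{-1/2}F_E\|+N^{1/2}\|G_E^*F_E\|\big)\\&\lesssim\eta^{1/2}\|u_E\|\,\big\langle(\Omega_E^{-1}+\operatorname{Im}G_E)F_E,F_E\big\rangle^{1/2}.\end{aligned}$$
By Cauchy–Schwarz in $E$ and Proposition 4, the integral is $\lessapprox N^{1/2}\|F\|_{L^2L^1}$. This proves (2).

Covering $[0,1]$ by $O(\eta)$ intervals gives the bound $(N\eta)^{1/2}N^\varepsilon=N^{47/48+\varepsilon}$ in $L^2([0,1];L^\infty)$. Interpolating with (8) and summing over $N$ proves (3). ∎

## 6. Proof of Theorem 1

Fix a realization for which Section 2 and Theorem 2 hold. Let $\mathcal N(u)=\lambda|u|^{p-1}u$, and fix any $q$ with $\max(2,p-1)\le q<25/12$. Then
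$$|\mathcal N(u)-\mathcal N(u')|\lesssim(1+|u|+|u'|)^q|u-u'|.\tag{30}$$
Since $\mathcal N$ maps $\mathcal H^1$ to $L^{6/5}\subset\mathcal H^{-1}$, energy solutions satisfy Duhamel's formula. They are continuous in $L^2$ and weakly continuous in $\mathcal H^1$.

Because $W$ is rough, the nonlinearity does not preserve $e^WH^1$, even on bounded functions. We therefore prove an a priori bound that needs only $1/24$ of a derivative on $\mathcal N(u)$.

**Proposition 10.** *Let $\lambda\in\mathbb R$. Let $u$ be an energy solution on an interval of length at most one, with $\|u\|_{L^\infty\mathcal H^1}\le B$. Then $\|u\|_{L^qL^\infty}\le C(B)$ on this interval.*

*Proof.* Constants may depend on $B$. Put $u_N=\Pi_Nu$ and $y_N=\|u_N\|_{L^2L^\infty}$. By the embedding $\mathcal H^1\subset L^6$ and (8), at each time
$$\|u_N\|_2\lesssim N^{-1},\qquad\|u_N\|_6\lesssim1,\qquad\|u_N\|_\infty\lessapprox N^{1/2}.\tag{31}$$

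Cut the interval into $O(\eta)$ pieces of length at most $1/\eta$. On each piece, Duhamel's formula and (2) bound the $L^2L^\infty$ norm of $u_N$ by
$$CN^{1/2+\varepsilon}\big(N^{-1}+\eta^{-1/2}\|\Pi_N\mathcal N(u)\|_{L^2L^2}\big),$$
where the last norm is taken over that piece. Summing squares gives
$$y_N\lessapprox N^{-1/48}+N^{1/48}\|\Pi_N\mathcal N(u)\|_{L^2L^2}.\tag{32}$$

Let $w=\sum_{M\le N^2}u_M$. Then $\|w\|_{\mathcal H^1}\le B$, and
$$\|u-w\|_{12/5}\le\|u-w\|_2^{3/4}\|u-w\|_6^{1/4}\lesssim N^{-3/2}.$$
By duality $\|\Pi_N\|_{6/5\to2}\lesssim N$. Since $q/6+5/12\le5/6$, (30) gives
$$\|\Pi_N(\mathcal N(u)-\mathcal N(w))\|\lesssim N^{-1/2}.\tag{33}$$

Since $e^{-W}w$ is bounded in $H^1$ and $e^W\in C^{1/3}$, interpolation between $L^2$ and $L^6$ gives $\|w(\cdot+h)-w\|_{36/7}\lesssim|h|^{1/12}$. As $q/7+7/36\le1/2$, (30) yields
$$\|\mathcal N(w)(\cdot+h)-\mathcal N(w)\|\lesssim(1+\|w\|_7)^q|h|^{1/12}.$$
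This bounds $\mathcal N(w)$ in $H^{1/24}=\mathcal H^{1/24}$. Using $2q\le7$, we get
$$\|\Pi_N\mathcal N(w)\|_{L^2L^2}\lesssim N^{-1/24}(1+\|w\|_{L^7L^7})^q.\tag{34}$$

By (31), $\|u_M\|_{L^7L^7}^7\le\|u_M\|_{L^\infty L^6}^6\|u_M\|_{L^1L^\infty}\lesssim y_M$. Combining this with (32)–(34),
$$y_N\lessapprox N^{-1/48}\Big(1+\sum_{M\le N^2}y_M^{1/7}\Big)^q.\tag{35}$$

Suppose that $y_M\lesssim M^\alpha$ for all $M$, with $\alpha\ge0$. By (31) this holds with $\alpha=1$. Since $2q/7<1$, (35) improves $\alpha$ to $\alpha-1/50$. After finitely many steps the exponent is negative, and the sum in (35) is bounded. Hence $y_N\lessapprox N^{-1/48}$. Interpolating with (31),
$$\|u_N\|_{L^qL^\infty}\lessapprox N^{\frac12-\frac{25}{24q}},$$
which is summable because $q<25/12$. ∎

**Uniqueness and stability.** For two energy solutions, Duhamel's formula, (30) and Gronwall's lemma give
$$\|u(t)-\tilde u(t)\|\le\|u(0)-\tilde u(0)\|\exp\Big(C\Big|\int_0^t(1+\|u\|_\infty+\|\tilde u\|_\infty)^q\Big|\Big).\tag{36}$$
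The integral is finite by Proposition 10. This proves uniqueness for every real $\lambda$.

**Existence and conservation.** Let $\lambda\ge0$, and define the energy
$$\mathsf E(u)=\tfrac12\langle Hu,u\rangle+\tfrac\lambda{p+1}\|u\|_{p+1}^{p+1}.$$
The Galerkin approximations in the eigenbasis of $H$ conserve mass and energy. They are therefore global, bounded in $\mathcal H^1$, and uniformly Lipschitz in $\mathcal H^{-1}$. A subsequence converges in $C([-T,T];L^{p+1})$ for every $T$. The limit is an energy solution with constant mass and $\mathsf E(u(t))\le\mathsf E(u_0)$.

Restart the construction from $u(t)$. By uniqueness it produces the same solution, so the reverse inequality also holds and energy is conserved.

By the compactness of $\mathcal H^1\subset L^{p+1}$,
$$u_n\rightharpoonup u\text{ in }\mathcal H^1\ \text{ and }\ \limsup\mathsf E(u_n)\le\mathsf E(u)\quad\Longrightarrow\quad u_n\to u\text{ in }\mathcal H^1.\tag{37}$$
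So weak continuity in time improves to strong continuity. This proves (a).

**Dependence on the data.** By conservation and Proposition 10, the integral in (36) is $O(1+|t|)$. This is the estimate in (b). If $u_0^n\to u_0$ in $\mathcal H^1$ and $t_n\to t$, then $u^n(t_n)\to u(t)$ in $L^2$, and the energies converge. By (37) the convergence holds in $\mathcal H^1$. This proves (b).

**Data in the domain.** By (8), $\operatorname{Dom}H\subset L^\infty$. The difference $u-u_0$ solves
$$(i\partial_t-H)(u-u_0)=\big(\mathcal N(u)-\mathcal N(u_0)\big)+\big(Hu_0+\mathcal N(u_0)\big).$$
Gronwall's lemma gives $\|u(h)-u_0\|\lesssim|h|$ for $|h|\le1$. Applying (b) to $u$ and $u(\cdot+h)$, we obtain $\|\partial_tu(t)\|\lesssim e^{C|t|}$ for almost every $t$.

For almost every $t$ we also have $u(t)\in L^\infty$, and so $Hu=i\partial_tu-\mathcal N(u)\in L^2$. At such times,
$$\|\mathcal N(u)\|\lesssim1+\|u\|_6^3\|u\|_\infty^{q-2}\lesssim1+\|Hu\|^{q-2}.$$
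Since $q-2<1$, it follows that $\|Hu(t)\|\lesssim e^{C|t|}$. By weak continuity this holds for all $t$.

Thus $u$ is locally bounded in $L^\infty$, and $\mathcal N(u)$ is locally Lipschitz in time with values in $L^2$. Differentiating Duhamel's formula gives $u\in C^1(\mathbb R;L^2)$, and the equation then gives $Hu\in C(\mathbb R;L^2)$. This proves (c).

**Convergence of the regularized solutions.** By passing to subsequences, we may assume that $(W_\delta,Z_\delta)\to(W,Z)$ almost surely. Put $v_\delta=e^{-W_\delta}u_\delta$ and $a_\delta=e^{2W_\delta}$. The bounds on mass and energy, together with (5), show that $v_\delta$ is bounded in $L^\infty H^1$. It solves
$$i\partial_t(a_\delta v_\delta)=-\operatorname{div}(a_\delta\nabla v_\delta)+Z_\delta v_\delta+\lambda a_\delta^{(p+1)/2}|v_\delta|^{p-1}v_\delta,$$
whose right side is bounded in $L^\infty H^{-1}$. Integrate from $t'$ to $t$ and pair with $v_\delta(t)-v_\delta(t')$. This gives $\|v_\delta(t)-v_\delta(t')\|^2\lesssim|t-t'|$.

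Hence $(v_\delta)$ is precompact in $C([-T,T];L^{p+1})$. For each limit point $v$, the function $e^Wv$ is an energy solution with datum $u_0$, so it equals $u$.

Finally, let $t_\delta\to t$. Then $v_\delta(t_\delta)\rightharpoonup v(t)$ in $H^1$. As functions of $v$, the regularized energies converge to $\mathsf E(e^Wv)$ uniformly on bounded subsets of $H^1$. Therefore
$$\limsup\mathsf E(e^Wv_\delta(t_\delta))\le\mathsf E(u_0)=\mathsf E(u(t)).$$
By (37), $v_\delta(t_\delta)\to v(t)$ in $H^1$. This proves (d). ∎
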